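# Ricci-positive metrics on manifolds of cohomogeneity two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed manifold with a cohomogeneity two action of a compact Lie group has an invariant metric of positive Ricci curvature exactly when its fundamental group is finite. This extends a theorem of Grove and Ziller from cohomogeneity one, and an example shows that it does not extend to cohomogeneity three. The proof has two ingredients. The first widens the corners of the orbit polygon along a long conical neck, and pays for the resulting negative curvature by shrinking the orbits. The second lifts such a weighted polygon to a Ricci-positive metric, with no assumption on the fundamental group of the orbits.

## 1. Introduction

### 1.1. Background and Main Results

Let a compact Lie group $G$ act smoothly on a closed connected manifold $M$. The *cohomogeneity* of the action is the dimension of $M/G$. By Myers' theorem, $M$ can have a Ricci-positive metric only if $\pi_1(M)$ is finite. When the cohomogeneity is small this condition is also sufficient, and the metric can be chosen invariant. This is due to Berestovskii [Be] for homogeneous spaces and to Grove and Ziller [GZ] in cohomogeneity one. In cohomogeneity four it fails, as the trivial action on a K3 surface shows. The question of what happens in between goes back to [GZ]; see also [BW].

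There are two kinds of partial results in cohomogeneity two. Searle and Wilhelm [SW] find an invariant Ricci-positive metric when $G$ is connected, the principal orbits have finite fundamental group, and the orbit space is Ricci-positive. However, a two-dimensional orbit space is typically a geodesic polygon with angles at most $\pi/2$. By Gauss–Bonnet, it cannot be positively curved once it has four vertices.

The other results concern tori. Bazaikin and Matvienko [BM] treat simply connected four-manifolds with $T^2$-actions, and [T] constructs a metric for each prescribed action on such a manifold. In higher dimensions, Corro and Galaz-García [CG] obtain metrics invariant under a subtorus, and Reiser [Re] gives examples invariant under a torus of cohomogeneity two.

Our main result settles the question for all groups and all actions.

**Theorem A.** *Let a compact Lie group $G$ act smoothly with cohomogeneity two on a closed connected manifold $M$. Then $M$ has a $G$-invariant metric of positive Ricci curvature if and only if $\pi_1(M)$ is finite.*

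The group may be disconnected, and the action need not be polar. The bound on the cohomogeneity is optimal.

**Theorem B.** *There is a smooth effective circle action on $S^2\times S^2$ that preserves no metric of positive Ricci curvature.*

### 1.2. Applications

For tori, Theorem A extends [T] to all dimensions and to finite fundamental groups.

**Corollary A.** *Every smooth effective $T^{n-2}$-action on a closed connected $n$-manifold with finite fundamental group preserves a Ricci-positive metric.*

Invariance of the fiber metric is what Nash's construction on fiber bundles [Na] requires, so we also obtain the following.

**Corollary B.** *Let $F$ be a closed connected $G$-manifold of cohomogeneity two with finite fundamental group. Every $F$-bundle with structure group $G$ over a closed Ricci-positive manifold has a Ricci-positive total space.*

## 2. Outline

### 2.1. The Work of Burdick and of Searle–Wilhelm

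Our starting point is Burdick's theorem that a convex boundary can be moved along a Ricci-positive isotopy [Bu, Theorem C and Appendix A]. He uses a nearly conical metric
$$dt^2+t^2\rho^2(t)g_{\lambda(t)}.$$
The link changes slowly as a function of $\log t$, and a slowly varying scale factor supplies the curvature that absorbs the errors. The method descends from Perelman's neck [Pe]; compare also [CN, Lemma 2.1].

We apply this idea at each vertex of the orbit polygon. There the link is an arc, and the isotopy stretches it to a length close to $\pi$. We put the scale factor on the orbits, so that shrinking fibers compensate for negative curvature in the base, as in Sha–Yang [SY]. Once the corners are this wide, the rest of the polygon can be spherical, however many vertices it has.

To pass from the polygon to $M$ we follow the scheme of [SW], which combines a Cheeger deformation [Ch] with a conformal change near the singular orbits. Two new difficulties arise. The orbits may have flat directions, which gain no curvature from the deformation. Also, the parameter of our deformation varies over the polygon and is only Lipschitz on $M$.

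### 2.2. Topological Reductions

Suppose that $\pi_1(M)$ is finite. The lifts of the elements of $G$ to the universal cover form a compact Lie group containing the deck transformations. We may therefore assume that $M$ is simply connected and that the action is effective.

Put $\Gamma=G/G^0$ and write $\mathfrak g=\mathfrak z\oplus\mathfrak s$, with $\mathfrak z$ central and $\mathfrak s$ semisimple. The projection to $\mathfrak z$ of a principal isotropy algebra is a rational $\Gamma$-invariant subspace. Choose a rational $\Gamma$-invariant complement $\mathfrak a$, and let $L$ be the closed connected normal subgroup with Lie algebra
$$\mathfrak l=\mathfrak a\oplus\mathfrak s .$$
It is transitive on the principal $G^0$-orbits, so by continuity it has the same orbits as $G^0$. Its principal isotropy algebras $\mathfrak h$ lie in $\mathfrak s$.

From now on, orbits and isotropy refer to $L$. Put $N=\dim\mathfrak s-\dim\mathfrak h$. By effectiveness, $N>0$ unless $\mathfrak s=0$. Fix a $\Gamma$-invariant inner product on $\mathfrak a$, and denote the dual inner product on $\mathfrak a^*$ by $C_0$.

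Let $P=M/L$. The slice representations have cohomogeneity two and hence are polar. Thus $P$ is an orbifold, and invariant metrics on $M$ induce smooth orbifold metrics on it [LT]. We need the converse.

**Lemma 2.1.** *Smooth orbifold functions on $P$ pull back to smooth functions on $M$. Every $\Gamma$-invariant orbifold metric on $P$ is induced by a $G$-invariant metric on $M$.*

*Proof.* For a polar action, every function or metric on a section that is invariant under the generalized Weyl group has a smooth invariant extension. In the case of a metric, the section remains a section [Me]. Applied to the slice representations, this proves the first claim, and proves the second near each orbit for the group $L$.

The quotient metric is determined by the values of the dual metric on differentials of invariant functions. So we may patch the dual metrics with an invariant partition of unity, and then average them over $G$. ∎

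Actions without singular orbits are treated in Section 3.3. If there is a singular orbit, then by [Br, Theorem IV.8.6] there are no exceptional orbits, and $P$ is a disk whose boundary consists of the singular orbits. This boundary has $k\ge0$ *vertices* $v$, with angles $\alpha_v\le\pi/2$, and is divided by them into *sides*. When $k=0$ there is one closed side.

Over the $i$-th side lies a submanifold of $M$ of some codimension $q+1\geq2$, whose isotropy groups act transitively on the normal spheres. Let $\mathfrak k$ be one of its isotropy algebras. The projection of $\mathfrak k$ to $\mathfrak a$ is constant along the side, and it is a quotient of
$$\mathfrak k/([\mathfrak k,\mathfrak k]+\mathfrak h)\cong H_1(S^q;\mathbf R).$$
It is therefore spanned by one vector $\xi_i$, which we take to have length $1/2$ unless it is zero. We write $\xi_i^2$ for the quadratic form $\chi\mapsto\chi(\xi_i)^2$ on $\mathfrak a^*$.

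**Lemma 2.2.** *The vectors $\xi_i$ span $\mathfrak a$.*

*Proof.* The principal part of $M$ fibers over an open disk, so its first real homology is that of an orbit, namely $\mathfrak l/(\mathfrak s+\mathfrak h)=\mathfrak a$. The orbits over the vertices have codimension at least three. Hence $H_1(M;\mathbf R)=0$ is the quotient of $\mathfrak a$ by the meridians of the strata of codimension two. These meridians are multiples of the $\xi_i$. ∎

### 2.3. Lifting Metrics from Polygons

A *weighted polygon* is a $\Gamma$-equivariant triple $(\bar g,u,C)$. Here $\bar g$ is an orbifold metric on $P$, $u$ is a positive function, and $C$ is a map from $P$ to the inner products on $\mathfrak a^*$. We require $u$ and $C$ to be smooth up to the sides, and smooth in the orbifold sense near the vertices. Their normal derivatives along the sides need not vanish.

Let $K$ be the Gauss curvature of $\bar g$, and put
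$$w=u^N(\det C)^{-1/2},\qquad \Delta_wf=\Delta f+\langle d\log w,df\rangle .$$

**Definition 2.3.** A weighted polygon is *positive* if the following hold on all of $P$, where $\partial_1,\partial_2$ is an orthonormal frame.

- **(P1)** $K\bar g-\operatorname{Hess}\log w-N(d\log u)^2-\frac14\operatorname{tr}(C^{-1}dC\,C^{-1}dC)>0$.
- **(P2)** $\Delta_wC-\sum_a\partial_aC\,C^{-1}\,\partial_aC>0$.
- **(P3)** Along the $i$-th side, $C(\chi,\chi)$ has zero normal derivative whenever $\chi(\xi_i)=0$.

The last two conditions are vacuous if $\mathfrak a=0$. To interpret the first two, consider the metric
$$\bar g+C^{-1}+u^2g_{\mathbf R^N}\quad\text{on}\quad P\times\mathfrak a\times\mathbf R^N.\tag{2.1}$$
Its Ricci tensor on $TP$ is the left side of (P1). On $\mathfrak a$, identified with $\mathfrak a^*$ by $C$, it is half the left side of (P2). The mixed terms vanish.

Theorem A rests on the following two statements.

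**Theorem C.** *If $P$ carries a positive weighted polygon structure, then $M$ has a $G$-invariant Ricci-positive metric.*

**Proposition 2.4.** *If the action has a singular orbit, then $P$ carries a positive weighted polygon structure.*

*Proof of Theorem A.* Necessity is Myers' theorem. For sufficiency, make the reductions of Section 2.2. If there is a singular orbit, combine Proposition 2.4 with Theorem C. Otherwise apply Proposition 3.3. ∎

### 2.4. Organization of Paper

Section 3 constructs the neck at a vertex, proves Proposition 2.4, and treats actions without singular orbits. Section 4 proves Theorem B. The proof of Theorem C is independent of these constructions and is given in Appendix A. The letter $c$ denotes a positive constant that may decrease from line to line.

## 3. The Weighted Polygon

### 3.1. Opening the Corners

At each vertex we label the two adjacent sides $+$ and $-$.

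**Lemma 3.1.** *Suppose $k\ge3$. There is $c>0$ such that for every $\delta>0$ there are an orbifold metric $\bar g$ on $P$, a piecewise continuous function $\lambda>0$, and two functions $\varphi_\pm\le0$ for each vertex, with the following properties.*

1. *The data are $\Gamma$-equivariant, and functions belonging to different vertices have disjoint supports.*
2. *The function $\varphi_\pm$ is smooth up to the sides and orbifold-smooth near the vertices. Its normal derivative vanishes on every side except the side labelled $\pm$.*
3. *$\lambda|d\varphi_\pm|+\lambda^2|\operatorname{Hess}\varphi_\pm|\le 1/c$ and $\lambda\Delta\varphi_\pm\le-c|d\varphi_\pm|$.*
4. *At each point, either $\lambda^2K\ge c$, or the functions of some vertex satisfy*
$$\lambda^2K\ge-\delta,\qquad|\varphi_+-\varphi_-|\le1/c,\qquad\lambda^2\operatorname{Hess}(\varphi_++\varphi_-)\le-c\,\bar g .$$

*Proof.* Start with a regular $k$-gon in the unit sphere with angles $2\Theta_0$, where $\pi/4<\Theta_0<\pi/2$. Near a vertex $v$ use polar coordinates $r$ and $y\in[-1,1]$, in which the sides are $y=\pm1$. Put $\tau=\log r$, and let a dot denote $d/d\tau$. We will replace the metric near $v$ by one of the form
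$$\bar g=dr^2+r^2\Theta(\tau)^2dy^2,\qquad K=-\frac{\dot\Theta+\ddot\Theta}{r^2\Theta}.\tag{3.1}$$
For a small $\rho>0$, the function $\Theta$ will interpolate between
$$\Theta_{\rm in}=\frac{\alpha_v}{4}\Big(1+\frac{\arctan(r/\rho)}{r/\rho}\Big)\qquad\text{and}\qquad\Theta_{\rm out}=\Theta_0\frac{\sin r}{r}.$$
The second gives the spherical metric. The first gives a smooth orbifold metric with angle $\alpha_v$ and $K>0$, which depends on $\rho$ only by scaling. Both take values in a fixed compact subinterval of $(0,\Theta_0]$. Their $\tau$-derivatives tend to zero as $r/\rho\to\infty$ and as $r\to0$, respectively.

*Step 1: a concave function on wide sectors.* Fix $\kappa>0$ with $\kappa^2\tan^2\Theta_0<1$, and put
$$\omega(\theta)=\tfrac12\log(\cos^2\theta-\kappa^2\sin^2\theta).$$
On the Euclidean sector $|\theta|\le\Theta_0$ we have, in Cartesian coordinates,
$$\tau+\omega(\theta)=\tfrac12\log(x_1-\kappa x_2)+\tfrac12\log(x_1+\kappa x_2).$$
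The Hessian of this function is negative definite and homogeneous of degree $-2$. Its Laplacian is $\omega''/r^2$, so $\omega''<0$.

For the metric (3.1), define
$$\Phi_\pm=\tau+\omega(\Theta y)\pm\omega'(\Theta)\,\Theta y .$$
Then $\partial_y\Phi_\pm=0$ along $y=\mp1$. If $\Theta$ is constant, the metric is flat and $\theta=\Theta y$ is harmonic. Hence
$$r^2\Delta\Phi_\pm\le-c,\qquad r^2\operatorname{Hess}(\Phi_++\Phi_-)\le-c\,\bar g.\tag{3.2}$$
In the polar orthonormal frame, the left sides are continuous functions of $(\Theta,\dot\Theta,\ddot\Theta,y)$. So there is $\delta_0>0$ such that (3.2) holds wherever
$$|\dot\Theta|+|\ddot\Theta|\le\delta_0.\tag{3.3}$$
There the quantities $|\Phi_\pm-\tau|$, $r|d\Phi_\pm|$ and $r^2|\operatorname{Hess}\Phi_\pm|$ are uniformly bounded.

*Step 2: the tip.* Take $\Theta=\Theta_{\rm in}$ and $\rho=1$ on the whole infinite sector. Using a radial cutoff, change $\Phi_+$ to $-r^2$ near the vertex. The result still satisfies $\partial_y\Phi_+=0$ along $y=-1$. It is strictly superharmonic outside a compact set $A$ that does not contain the vertex.

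Define $z$ by $dz=d\tau/\Theta$. The metric is then conformal to $dz^2+dy^2$ on the strip $\mathbf R\times[-1,1]$. The function
$$h=b-z^2+2(y+1)^2$$
is strictly subharmonic and has $\partial_yh=0$ along $y=-1$. The set $\{h\ge0\}$ is compact in the strip, and $h>0$ on $A$ if $b$ is large.

Let $F$ be smooth and convex, with $F=0$ on $(-\infty,0]$ and $F'>0$ on $(0,\infty)$. Then $F(h)$ is subharmonic, and strictly so on $A$. Subtracting a large multiple of $F(h)$ makes $\Phi_+$ strictly superharmonic everywhere.

Modify $\Phi_-$ symmetrically. For general $\rho$, rescale these functions and add $\log\rho$. Choose $R$, independent of $\rho$, so that for $r\ge R\rho$ the functions are unmodified and $\Theta_{\rm in}$ satisfies (3.3).

*Step 3: the outer end.* Let $\mu$ be smooth, concave and nondecreasing, with $\mu(x)=x$ for $x\le-1$ and $\mu(x)=0$ for $x\ge1$. Set
$$\varphi_\pm=\mu(\Phi_\pm-\tau_0),$$
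extended by zero. Fix $\tau_0$ so negative that the supports at different vertices are disjoint and $\Theta_{\rm out}$ satisfies (3.3) on them. Then fix $r_0>0$ such that, for all small $\rho$, we have $\Phi_\pm-\tau_0\le-1$ on $\{r\le r_0\}$.

*Step 4: the neck.* Put $\Theta=(1-\zeta)\Theta_{\rm in}+\zeta\Theta_{\rm out}$, where $\zeta(\tau)$ rises from $0$ to $1$ on the middle third of $[\log(R\rho),\log r_0]$. The length of this interval tends to infinity as $\rho\to0$. We can therefore arrange that $|\dot\Theta|+|\ddot\Theta|\to0$ uniformly on the middle third. Elsewhere $K>0$. For small $\rho$, both (3.3) and $r^2K\ge-\delta$ thus hold on the whole neck $R\rho\le r\le r_0$.

Set $\lambda=\rho$ on the tip $r<R\rho$, set $\lambda=r$ on the neck, and set $\lambda=1$ on the rest of the polygon. On the neck, property (3) and the second alternative in (4) follow from Step 1. On the tip, the data are independent of $\rho$ up to scaling and additive constants, so (3) and the first alternative follow by compactness. On the rest we have $K=1$ and the data are independent of $\rho$. There (3) follows from (3.2) together with
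$$d\varphi_\pm=\mu'\,d\Phi_\pm,\qquad\Delta\varphi_\pm\le\mu'\Delta\Phi_\pm .$$

The resulting orbifold has the same angles as $P$, in the same cyclic order. A finite group acting on a disk and preserving $k\geq3$ boundary points is conjugate to a group of symmetries of the regular $k$-gon. Our construction respects all such symmetries that preserve the angles. Compact two-orbifolds have unique smooth structures, so the result can be identified $\Gamma$-equivariantly with $P$. ∎

### 3.2. Choosing the Weights

We first arrange everything except the strict inequality (P2).

**Lemma 3.2.** *There is a weighted polygon that satisfies (P1) and (P3) and for which, locally,*
$$C=C_1+\sum_jf_j\eta_j^2,\qquad\Delta_w\log f_j\ge c\,|d\log f_j|.\tag{3.4}$$
*Here $C_1>0$ and $\eta_j\in\mathfrak a$ are constant, $f_j>0$, and the sum may be empty.*

*Proof.* If $k\le2$, the orbifold Euler characteristic of $P$ is positive. Start with any $\Gamma$-invariant orbifold metric, and solve $\Delta f=K-\overline K$, where $\overline K>0$ is the mean value of $K$. The conformal factor $e^{2f}$ gives an invariant metric of positive curvature. Take $u=1$ and $C=C_0$.

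Let $k\ge3$. We use Lemma 3.1 and a small number $p>0$.

*Case $\mathfrak s\ne0$.* Put
$$u=\exp\Big(p\sum_v(\varphi_++\varphi_-)\Big),\qquad C=C_0,\qquad n_\pm=N .$$

*Case $\mathfrak s=0$.* Now every $\xi_i$ is nonzero. Let $\xi_\pm$ be the vectors of the two sides at $v$, and put
$$u=1,\qquad C=C_0+\sum_v\sum_\pm(f_\pm-1)\xi_\pm^2,\qquad f_\pm=e^{-2p\varphi_\pm}\ge1 .$$
Near $v$ we have $C=C_1+f_+\xi_+^2+f_-\xi_-^2$, where $C_1=C_0-\xi_+^2-\xi_-^2>0$. Since $\xi_+$ and $\xi_-$ have the same length, an orthogonal reflection exchanges them and preserves $C_1$. Thus
$$\det C=(1+\beta f_++\beta f_-+\gamma f_+f_-)\det C_1$$
for constants $\beta>0$ and $\gamma\ge0$. Put
$$n_\pm=\frac{\partial\log\det C}{\partial\log f_\pm}=\frac{\beta f_\pm+\gamma f_+f_-}{1+\beta f_++\beta f_-+\gamma f_+f_-}.$$

In both cases (P3) holds, by Lemma 3.1(2). Near $v$ we have
$$d\log w=p\,(n_+d\varphi_++n_-d\varphi_-).$$
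The functions $n_\pm$ are bounded and satisfy
$$n_++n_-\ge c,\qquad|n_+-n_-|\le p\,|\varphi_+-\varphi_-|,\qquad dn_\pm=O(p/\lambda).$$
The left side of (P1) is therefore
$$K\bar g-p\,(n_+\operatorname{Hess}\varphi_++n_-\operatorname{Hess}\varphi_-)+O(p^2/\lambda^2),$$
with constants independent of $p$ and $\delta$. Under the two alternatives of Lemma 3.1(4), this is at least
$$\lambda^{-2}\big(c-O(p)\big)\qquad\text{or}\qquad\lambda^{-2}\big(cp-O(p^2)-\delta\big).$$
Choosing first $p$ and then $\delta$ small gives (P1). Finally, for small $p$,
$$\lambda\Delta_w\varphi_\pm\le-\big(c-O(p)\big)|d\varphi_\pm|,$$
which gives (3.4). ∎

*Proof of Proposition 2.4.* Start with the weighted polygon of Lemma 3.2. For each side $i$, solve the Neumann problem
$$\Delta_w\psi_i=1 .$$
We prescribe as outward normal derivative a smooth function with compact support in the $i$-th open side, normalized so that $\int_{\partial P}w\,\partial_\nu\psi_i=\int_Pw$. By elliptic regularity, $\psi_i$ is smooth up to the sides. By reflection, it is orbifold-smooth near the vertices. We choose the boundary data equivariantly and give $\psi_i$ mean value zero.

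For small $\epsilon>0$, replace $C$ by
$$C+\epsilon\sum_ie^{\psi_i}\xi_i^2 ,$$
an expression modelled on Guillemin's toric metrics [Gu]. Conditions (P1) and (P3) persist. The form $d\log w$ changes by $O(\epsilon)$. With respect to the new weight, the old functions $\log f_j$ are therefore still $\Delta_w$-subharmonic, by (3.4), and $\Delta_w\psi_i>0$.

Write the new $C$ locally as $C_1+\sum_jf_j\eta_j^2$, now including the added terms. For $\chi,\chi'\in\mathfrak a^*$, the Cauchy–Schwarz inequality gives
$$\partial_aC(\chi,\chi')^2\le C(\chi',\chi')\sum_j\frac{(\partial_af_j)^2}{f_j}\,\chi(\eta_j)^2 .$$
Maximizing over $\chi'$ with $C(\chi',\chi')=1$, we find
$$\Delta_wC-\sum_a\partial_aC\,C^{-1}\partial_aC\ \ge\ \sum_jf_j(\Delta_w\log f_j)\,\eta_j^2\ \ge\ \epsilon\sum_ie^{\psi_i}(\Delta_w\psi_i)\,\xi_i^2 .$$
The right side is positive definite by Lemma 2.2. This is (P2). ∎

### 3.3. Actions without Singular Orbits

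This case is a variant of Bérard-Bergery's construction on circle bundles [BB].

**Proposition 3.3.** *In the setting of Section 2.2, suppose all orbits have the same dimension. Then $M$ has a $G$-invariant Ricci-positive metric.*

*Proof.* The orbifold fundamental group of $P$ is a quotient of $\pi_1(M)$, so it is trivial. Hence $P$ is orientable and has positive Euler characteristic. As in Lemma 3.2, it has a $\Gamma$-invariant metric $\bar g$ with $K>0$.

Let $S\subset L$ be the connected subgroup with Lie algebra $\mathfrak s$, and write $V^*$ for the action field of $V\in\mathfrak l$. All isotropy algebras lie in $\mathfrak s$. So there is a $G$-equivariant $\mathfrak a$-valued one-form $\vartheta$ that vanishes on the $S$-orbits and satisfies $\vartheta(V^*)=V$ for $V\in\mathfrak a$.

The form $d\vartheta$ is basic. By the Hodge theorem on $P$, we may subtract an equivariant basic form from $\vartheta$ so that $d\vartheta=e\,dA_{\bar g}$ with $e\in\mathfrak a$ constant. If a nonzero $\chi\in\mathfrak a^*$ annihilated $e$, then $\chi\circ\vartheta$ would be closed and not exact. Thus $\mathfrak a=\mathbf Re$.

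Choose a $G$-invariant metric that equals $\bar g+\delta^2|\vartheta|^2$ on the normal spaces of the $S$-orbits. If $e=0$, the local quotients by $S$ are positively curved surfaces. Otherwise they are three-dimensional, with Ricci eigenvalues
$$K-\tfrac12\delta^2|e|^2,\qquad K-\tfrac12\delta^2|e|^2,\qquad\tfrac12\delta^2|e|^2 .$$
These are positive for small $\delta$. A Cheeger deformation along $S$ finishes the proof; see Remark A.3. ∎

## 4. An Obstruction in Cohomogeneity Three

The idea of passing to a branched double cover of the orbit space is due to Grove and Wilking [GW], who used it for nonnegative sectional curvature.

*Proof of Theorem B.* Let $S^1$ act on $S^4\subset\mathbf C^2\oplus\mathbf R$ with weights $3$ and $4$. The orbit space is $S^3$, and the non-free orbits form an unknotted circle in it. Removing an invariant tubular neighborhood of a free orbit leaves $S^2\times D^2$. Its double is $M=S^2\times S^2$. The orbit space $X=M/S^1$ is a three-sphere in which the non-free orbits form a two-component unlink.

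Suppose $M$ has an invariant metric with $\operatorname{Ric}\ge\delta>0$. The double cover of $X$ branched along the unlink is $S^2\times S^1$. Let $Y$ be the universal cover of this double cover, with the lifted length metric. It is complete, locally compact and unbounded.

We claim that a shortest path between two regular points of $Y$ avoids the branch set. Otherwise, consider the first branch point it meets. Blowing up at this point shows that the incoming direction is at distance $\pi$ from some other direction. There are two possibilities.

- Over a fixed point, the space of directions is a surface of revolution whose poles are at distance $\pi/2$. Its diameter is $\pi/2$, so this is impossible.
- Over an orbit with isotropy $\mathbf Z_m$, where $m\in\{3,4\}$, the space of directions is the spherical suspension of a circle of length $4\pi/m<2\pi$. The incoming direction must then be a pole. The horizontal geodesic of $M$ lying over the initial segment thus arrives tangent to the fixed set of $\mathbf Z_m$. That set is totally geodesic, so the geodesic lies in it, a contradiction.

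This proves the claim. Let $u$ be the length of the orbits. On the regular part, O'Neill's formula gives $\operatorname{Ric}_X-u^{-1}\operatorname{Hess}u\ge\delta$. Along a shortest path, for any $f$ vanishing at the endpoints, the second variation formula gives $\int\operatorname{Ric}_Xf^2\le2\int f'^2$. Integration by parts gives $-\int f^2u''/u\le\int f'^2$. Hence
$$\delta\int f^2\le3\int f'^2 ,$$
and the path has length at most $\pi\sqrt{3/\delta}$. This contradicts the unboundedness of $Y$. ∎

## Appendix A. Lifting Positive Weighted Polygons

### A.1. A family of metrics

Let $(\bar g,u,C)$ be a positive weighted polygon, and let $g_0$ be a $G$-invariant metric inducing $\bar g$, as in Lemma 2.1. Let $Q_{\mathfrak s}$ be the negative of the Killing form. Then
$$Q=C^{-1}\oplus u^2Q_{\mathfrak s}$$
is a $G$-equivariant family of $\operatorname{Ad}_L$-invariant inner products on $\mathfrak l$, parametrized by $M$.

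Let $(s,t)$ be Fermi coordinates along a side. On $M$, the function $s$ is smooth and $t$ is the distance to the singular stratum. Put $D(s)=\partial_tQ(s,0)$, which has compact support in the open sides. The difference $Q-tD(s)$ is a function of $s$ plus $t^2$ times a smooth function of $(s,t)$, so it is $C^2$ on $M$.

Fix a smooth even function $\sigma$ with $\sigma(t)=|t|$ for $|t|\ge1$, and set
$$\sigma_\varepsilon(t)=\varepsilon\sigma(t/\varepsilon),\qquad Q_\varepsilon=Q+(\sigma_\varepsilon(t)-t)D(s).$$
Then $Q_\varepsilon$ is $C^2$ on $M$ and uniformly bounded in $C^1$, and
$$\operatorname{Hess}_{g_0}Q_\varepsilon=\operatorname{Hess}_{g_0}\sigma_\varepsilon(t)\otimes D+O(1).\tag{A.1}$$

Give $M\times L$ the metric $\hat g=g_0+\varepsilon^2Q_\varepsilon$. The map $(x,l)\mapsto lx$ is the quotient by a free isometric action of $L$. It induces a $G$-invariant $C^2$ metric $g_\varepsilon$ on $M$. For constant $Q$ this is the Cheeger deformation of $g_0$.

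We write a tangent vector at $(x,1)$ as $Z=(Z_M,\varepsilon^{-1}Z_L)$. Lengths and orthogonality in $\mathfrak l$ refer to $Q_\varepsilon(x)$, so that $|Z|^2=|Z_M|^2+|Z_L|^2$. The vertical space consists of the values of the Killing fields $\hat V=(V^*,-V)$. Thus $Z$ is horizontal if and only if
$$g_0(Z_M,V^*)=\varepsilon\,Q_\varepsilon(Z_L,V)\quad\text{for all }V\in\mathfrak l.\tag{A.2}$$
We identify tangent vectors of $(M,g_\varepsilon)$ with their horizontal lifts.

### A.2. Curvature bounds

Let $R^0$ be the curvature tensor of $g_0+Q_\varepsilon$ on $M\times\mathfrak l$, where $\mathfrak l$ is regarded as a vector space. We evaluate it on the pairs $(Z_M,Z_L)$. The fibers $\{x\}\times L$ are bi-invariant and have parallel second fundamental form. So the curvature of $\hat g$ is $R^0$ plus the intrinsic curvature of these fibers.

Let $E_j$ be a horizontal orthonormal basis and let $\mathcal A$ be the O'Neill tensor. O'Neill's formula gives
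$$\operatorname{Ric}_{g_\varepsilon}(Z,Z)=\mathcal N(Z)+\sum_jR^0(Z,E_j,E_j,Z),\tag{A.3}$$
where
$$\mathcal N(Z)=\sum_j\Big(\frac{|[Z_L,E_{j,L}]|^2}{4\varepsilon^2}+3|\mathcal A_ZE_j|^2\Big)\ge0 .$$
For horizontal $Z$ and $E$ we have $\hat g(\mathcal A_ZE,\hat V)=-\hat g(\hat\nabla_Z\hat V,E)$. Hence, with $\nabla$ the connection of $g_0$,
$$\hat g(\mathcal A_ZE,\hat V)=-g_0(\nabla_{Z_M}V^*,E_M)\pm\tfrac12Q_\varepsilon(V,[Z_L,E_L])+O(\varepsilon)|V||Z||E|.\tag{A.4}$$
The sign will not matter, and the error involves only first derivatives of $Q_\varepsilon$.

**Lemma A.1.** *Let $\mathfrak k\subset\mathfrak l$ be a subalgebra. If $U\in\mathfrak k^\perp$ and $[U,\mathfrak k^\perp]=0$, then $U\in\mathfrak a$.*

*Proof.* By invariance of the inner product, $[U,\mathfrak k]$ is orthogonal to both $\mathfrak k$ and $\mathfrak k^\perp$. So $U$ is central. ∎

**Proposition A.2.** *There is $c_0>0$ such that, on any given compact set of principal points, $\operatorname{Ric}_{g_\varepsilon}\ge c_0$ for all sufficiently small $\varepsilon$.*

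*Proof.* By (P1), (P2) and compactness of $P$, the Ricci tensor of (2.1) is at least some $2c_0>0$ on $TP\oplus\mathfrak a$.

Suppose that $\operatorname{Ric}_{g_\varepsilon}(Z_\varepsilon,Z_\varepsilon)<c_0$ for unit vectors based in the compact set, along a sequence $\varepsilon\to0$. After passing to a subsequence, the base points converge to a principal point $x$, and the pairs $(Z_{\varepsilon,M},Z_{\varepsilon,L})$ converge to a pair $(X,U)$. Near $x$ we eventually have $Q_\varepsilon=Q$.

By (A.2), the horizontal spaces converge to $\nu_x\oplus\mathfrak h^\perp$, where $\nu_x$ is the normal space of the orbit. Since $R^0$ is bounded near $x$, the numbers $\mathcal N(Z_\varepsilon)$ are bounded. Thus $[U,\mathfrak h^\perp]=0$, and $U\in\mathfrak a$ by Lemma A.1.

Vectors $E=(E_M,0)$ with $E_M$ normal to the orbit are horizontal for every $\varepsilon$. For these, (A.4) shows that
$$\liminf|\mathcal A_{Z_\varepsilon}E|\ge\sup_{V^*(x)\neq0}\frac{|g_0(\nabla_XV^*,E_M)|}{|V^*|}.$$
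The right side is the norm of the O'Neill tensor of $(M,g_0)\to(P,\bar g)$ on $X$ and $E_M$. In (A.3), these terms convert the curvature of $g_0$ on $\nu_x$ into that of $\bar g$.

The other components of $R^0$ on $\nu_x\oplus\mathfrak h^\perp$ agree with the curvature of (2.1). Indeed, $\mathfrak h^\perp$ is the sum of $\mathfrak a$ and an $N$-dimensional subspace of $\mathfrak s$, and the Hessian of an invariant function restricts on $\nu_x$ to its Hessian on $P$. Therefore $\liminf\operatorname{Ric}_{g_\varepsilon}(Z_\varepsilon,Z_\varepsilon)$ is at least the Ricci curvature of (2.1) on $(X,U)$. This is at least $2c_0$, a contradiction. ∎

**Remark A.3.** This argument needs only that the orbits near $x$ have constant dimension. Apply it to a closed connected semisimple normal subgroup whose orbits all have the same dimension, with $Q$ constant. Then $U=0$, and the limit is bounded below by the Ricci curvature of the local quotients. This is the statement used in Proposition 3.3; compare [Na, SW].

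Near the sides, the term (A.1) is unbounded as $\varepsilon\to0$. We show that it is controlled by the curvature that the Cheeger deformation concentrates there. This concentration was first exploited by Lawson and Yau [LY].

**Proposition A.4.** *There is a constant $\Lambda_0>0$ such that $\operatorname{Ric}_{g_\varepsilon}\ge-\Lambda_0$ on $M$ for all small $\varepsilon$.*

*Proof.* By (A.1), (A.3) and continuity, it suffices to consider principal points $y$ with $s\in\operatorname{supp}D$ and $t$ smaller than a fixed constant. We write $\lesssim$ for inequalities up to a factor independent of $y$ and $\varepsilon$.

Let $x$ be the nearest singular point, let $\mathfrak k$ be its isotropy algebra, and let $\mathfrak h\subset\mathfrak k$ be that of $y$. The space
$$T^{\rm s}=\{V^*(y):V\in\mathfrak k\}$$
is tangent to the normal sphere through $y$. Denote the projection of $Z_M$ to $T^{\rm s}$ by $Z^{\rm s}$.

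Identify $T_yM$ with $T_xM$ by parallel transport along the normal geodesic. For $V\in\mathfrak k$, the expansion of Jacobi fields gives
$$V^*(y)=t\,V\cdot\partial_t+O(t^3)|V|,\qquad\nabla V^*(y)=V\cdot{}+O(t)|V|,\tag{A.5}$$
where the dot denotes the isotropy representation. This representation preserves the tangent and normal spaces of the stratum. On $\mathfrak k\cap\mathfrak h^\perp$, the norm $|V\cdot\partial_t|$ is comparable to $|V|$. For $W\in\mathfrak k^\perp$, the vector $W^*(y)$ is within $O(t)|W|$ of a vector tangent to the stratum whose length is comparable to $|W|$.

Fix a horizontal unit vector $Z$, and put
$$\ell=t+\varepsilon,\qquad m=1+\mathcal N(Z)^{1/2}.$$
Let $E$ be horizontal. From (A.2) and the definition of $\mathcal N$,
$$|E^{\rm s}|\lesssim\frac{\varepsilon}{\ell}|E|,\qquad|[Z_L,E_L]|\lesssim\varepsilon m|E|.\tag{A.6}$$
For $V\in\mathfrak k$ we have $|\hat V|\lesssim\ell|V|$. So (A.4) gives
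$$|g_0(\nabla_{Z_M}V^*,E_M)|\lesssim\ell m|V||E|.\tag{A.7}$$
We draw three conclusions.

*(i) $|Z^{\rm s}|\lesssim\ell m$.* Take $E=(\partial_t,0)$ in (A.7), and use (A.5) and the skew-symmetry of $\nabla V^*$.

*(ii) If $t\le\varepsilon$, then $|dt(Z_M)|\lesssim\varepsilon m$.* Take a unit vector $V\in\mathfrak k\cap\mathfrak h^\perp$ and put $e=V^*/|V^*|$. For all $W\in\mathfrak l$ we have $|g_0(e,W^*)|\lesssim t|W|$. By (A.2), there is a horizontal $E$ with $E_M=e$ and $|E|\lesssim1$. By (A.5), the vector $\nabla_eV^*$ is within $O(t)$ of $\mathbf R\partial_t\oplus T^{\rm s}$, and its $\partial_t$-component is bounded away from zero. Now apply (A.7) and (i).

*(iii) $|D(Z_L,Z_L)|\lesssim\ell^2m/\varepsilon$.* Write $Z_L=Z'+Z''$ with $Z'\in\mathfrak k$ and $Z''\in\mathfrak k^\perp$. By (A.2) and (i),
$$|Z'|\lesssim\frac t\varepsilon|Z^{\rm s}|\lesssim\frac{\ell^2m}{\varepsilon}.$$
For a unit vector $W\in\mathfrak k^\perp$ we have $|Q_\varepsilon(W,V)|\lesssim|V^*(y)|$ for all $V\in\mathfrak l$. So there is a horizontal $E$ with $E_L=W$ and $|E|\lesssim1$. From (A.6) we get $|[Z'',W]|\lesssim\ell^2m/\varepsilon$.

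The space $\mathfrak a_0=\mathfrak a\cap\mathfrak k^\perp$ is the orthogonal complement of $\xi_i$ in $\mathfrak a$, so its dimension is constant along the side. Lemma A.1 and compactness therefore give
$$\operatorname{dist}(Z_L,\mathfrak a_0)\lesssim\ell^2m/\varepsilon .$$
On $\mathfrak a$ we have $D=-C^{-1}(\partial_tC)C^{-1}$. Hence (P3) says that the quadratic form $D$ vanishes on the $Q(x)$-orthogonal complement of $\xi_i$. Since $Q_\varepsilon(y)=Q(x)+O(\ell)$, the form $D$ is $O(\ell)$ on $\mathfrak a_0$. As $\ell\le\ell^2/\varepsilon$, this proves (iii).

We can now estimate $R^0$. Up to a bounded error, $\operatorname{Hess}_{g_0}\sigma_\varepsilon(t)$ equals
$$H=\sigma_\varepsilon''\,dt^2+\frac{\sigma_\varepsilon'}{t}\,g_0|_{T^{\rm s}} .$$
Here $|\sigma_\varepsilon'/t|\lesssim1/\ell$, while $|\sigma_\varepsilon''|\lesssim1/\varepsilon$ and $\sigma''_\varepsilon=0$ for $t\ge\varepsilon$. For a horizontal unit vector $E$, (A.1) shows that $R^0(Z,E,E,Z)$ equals
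$$-\tfrac12H(Z_M,Z_M)D(E_L,E_L)+H(Z_M,E_M)D(Z_L,E_L)-\tfrac12H(E_M,E_M)D(Z_L,Z_L)$$
up to a bounded error. By (i), (ii) and (A.6),
$$|H(Z_M,Z_M)|\lesssim\ell m^2,\qquad|H(Z_M,E_M)|\lesssim m,\qquad|H(E_M,E_M)|\lesssim\varepsilon^2/\ell^3 .$$
Together with (iii), this gives $|R^0(Z,E,E,Z)|\lesssim\ell m^2+m$. By (A.3),
$$\operatorname{Ric}_{g_\varepsilon}(Z,Z)\ge(m-1)^2-O(\ell m^2+m).$$
For small $\ell$, the right side has a lower bound independent of $m$. ∎

### A.3. Proof of Theorem C

The last step is the conformal change of [SW]. We include the version we need.

**Lemma A.5.** *Given $\Lambda>0$ and $0<\delta<1$, there is a smooth $G$-invariant function $\phi$ with $|d\phi|_{g_0}\le\delta$ and $\operatorname{Hess}_{g_0}\phi\le\delta g_0$ that has the following property. At every principal point of some open neighborhood $\Omega$ of the singular set, there is a unit vector $X$ normal to the orbit with $\operatorname{Hess}_{g_0}\phi(X,X)\le-\Lambda$.*

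*Proof.* For every $\delta'>0$ there is a smooth even function $f$, supported in $[-\delta',\delta']$, with
$$|f|+|f'|\le\delta',\qquad f'\le0\ \text{ on }[0,\infty),\qquad f''\le\delta',\qquad f''(0)=-\Lambda-2 .$$
To obtain it, let $f'$ drop quickly to a tiny negative value and then return slowly to zero.

If $r$ is the distance to a stratum, then $\operatorname{Hess}r$ is bounded below near any compact part of the stratum. Hence
$$\operatorname{Hess}f(r)=f''dr^2+f'\operatorname{Hess}r\le O(\delta'),$$
and its value on $\nabla r$ is $f''(r)$.

First take the sum of the functions $f(r)$ over the vertex orbits. This has the required properties near those orbits. Then add a term $\zeta(s)\tilde f(t)$ for each side. Here $0\le\zeta\le1$ has compact support in the open side and equals $1$ on the part not yet covered. The function $\tilde f$ is chosen like $f$, with a smaller $\delta'$ depending on $\zeta$. The derivatives of $\zeta$ then contribute arbitrarily little. All choices can be made $\Gamma$-equivariantly. ∎

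*Proof of Theorem C.* Apply Lemma A.5 with $\Lambda=\Lambda_0+1$. Since $\phi$ is invariant, its Hessian for $g_\varepsilon$ is the restriction of its Hessian for $\hat g$ to the horizontal space. Thus
$$\operatorname{Hess}_{g_\varepsilon}\phi(Z,Z)=\operatorname{Hess}_{g_0}\phi(Z_M,Z_M)+\tfrac12(\partial_{\nabla\phi}Q_\varepsilon)(Z_L,Z_L)\le O(\delta)|Z|^2,$$
uniformly in $\varepsilon$. Vectors normal to the orbits are horizontal, so $\Delta_{g_\varepsilon}\phi\le-\Lambda+O(\delta)$ on $\Omega$. Also $|d\phi|_{g_\varepsilon}\le\delta$.

With $n=\dim M$, the Ricci tensor of $e^{2\phi}g_\varepsilon$ is
$$\operatorname{Ric}_{g_\varepsilon}-(n-2)\big(\operatorname{Hess}\phi-d\phi^2\big)-\big(\Delta\phi+(n-2)|d\phi|^2\big)g_\varepsilon .$$
On $\Omega$ it is at least $(1-O(\delta))g_\varepsilon$, by Proposition A.4. On the compact set $M\setminus\Omega$ it is at least $(c_0-O(\delta))g_\varepsilon$ for small $\varepsilon$, by Proposition A.2. The constant $c_0$ does not depend on $\Omega$. We may therefore choose first $\delta$ and then $\varepsilon$ so that both bounds are positive.

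This gives a $G$-invariant Ricci-positive metric of class $C^2$. Approximating it in $C^2$ by a smooth metric and averaging over $G$ completes the proof. ∎

## References

[BB] L. Bérard-Bergery, *Certains fibrés à courbure de Ricci positive*, C. R. Acad. Sci. Paris 286 (1978).

[Be] V. N. Berestovskii, *Homogeneous Riemannian manifolds of positive Ricci curvature*, Math. Notes 58 (1995).

[BM] Ya. V. Bazaikin and I. V. Matvienko, *On four-dimensional $T^2$-manifolds of positive Ricci curvature*, Siberian Math. J. 48 (2007).

[Br] G. E. Bredon, *Introduction to Compact Transformation Groups*, Academic Press, 1972.

[Bu] B. L. Burdick, *Ricci-positive metrics on connected sums of products with arbitrarily many spheres*, arXiv:1811.11906.

[BW] S. Bechtluft-Sachs and D. J. Wraith, *On the curvature of $G$-manifolds with finitely many non-principal orbits*, Geom. Dedicata 162 (2013).

[CG] D. Corro and F. Galaz-García, *Positive Ricci curvature on simply-connected manifolds with cohomogeneity-two torus actions*, Proc. Amer. Math. Soc. 148 (2020).

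[Ch] J. Cheeger, *Some examples of manifolds of nonnegative curvature*, J. Differential Geom. 8 (1973).

[CN] T. H. Colding and A. Naber, *Characterization of tangent cones of noncollapsed limits with lower Ricci bounds and applications*, Geom. Funct. Anal. 23 (2013).

[Gu] V. Guillemin, *Kaehler structures on toric varieties*, J. Differential Geom. 40 (1994).

[GW] K. Grove and B. Wilking, *A knot characterization and 4-manifolds with nonnegative curvature and symmetry*, Geom. Topol. 18 (2014).

[GZ] K. Grove and W. Ziller, *Cohomogeneity one manifolds with positive Ricci curvature*, Invent. Math. 149 (2002).

[LT] A. Lytchak and G. Thorbergsson, *Curvature explosion in quotients and applications*, J. Differential Geom. 85 (2010).

[LY] H. B. Lawson and S.-T. Yau, *Scalar curvature, non-abelian group actions, and the degree of symmetry of exotic spheres*, Comment. Math. Helv. 49 (1974).

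[Me] R. A. E. Mendes, *Extending tensors on polar manifolds*, Math. Ann. 365 (2016).

[Na] J. C. Nash, *Positive Ricci curvature on fibre bundles*, J. Differential Geom. 14 (1979).

[Pe] G. Perelman, *Construction of manifolds of positive Ricci curvature with big volume and large Betti numbers*, in Comparison Geometry, MSRI Publ. 30, 1997.

[Re] P. Reiser, *Positive Ricci curvature on twisted suspensions*, arXiv:2401.06587.

[SW] C. Searle and F. Wilhelm, *How to lift positive Ricci curvature*, Geom. Topol. 19 (2015).

[SY] J.-P. Sha and D.-G. Yang, *Positive Ricci curvature on the connected sums of $S^n\times S^m$*, J. Differential Geom. 33 (1991).

[T] *Positive Ricci curvature for prescribed two-torus actions on simply connected four-manifolds*, arXiv:2612.37486.
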